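\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
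\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}

\begin{document}

\title[A decomposition theorem for smoothable log canonical varieties]
{A decomposition theorem for smoothable log canonical varieties with trivial canonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Beauville--Bogomolov decomposition holds for klt varieties and fails for log canonical
varieties in general. We prove it for all smoothable compact K\"ahler varieties with numerically
trivial canonical class that are log canonical and smooth in codimension two. More generally, we
prove it for log canonical limits of klt varieties in families that are locally trivial in
codimension two. Examples show that none of the three hypotheses (smoothable, log canonical, smooth
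in codimension two) can be dropped.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Up to a finite \'etale cover, a compact K\"ahler manifold with vanishing first Chern class is a
product of a torus and of simply connected Calabi--Yau and symplectic manifolds. This is the theorem
of Beauville and Bogomolov \cite{Bea}.

Druel and Guenancia \cite[Theorem A]{DG} proved a singular version for projective klt varieties that
are smooth in codimension two and have a projective smoothing. The klt case has since been settled.
Building on \cite{GKP,Dru,GGK}, H\"oring and Peternell \cite{HP} treated all projective klt
varieties, and Bakker, Guenancia and Lehn \cite{BGL} all compact K\"ahler ones. Recently Fu, Guo,
Song and Wang \cite{FGSW} showed, in the projective case, that the factors other than the torus can
be chosen with simply connected smooth locus.

For log canonical (lc) varieties the statement is false, as Bernasconi, Filipazzi, Patakfalvi and
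Tsakanikas \cite{BFPT} have shown. We prove that smoothability, which is superfluous for klt
varieties, restores the theorem for lc varieties that are smooth in codimension two. We use the
following notion of irreducible factor.

\begin{defn}\label{def:irr}
Let $X$ be a normal compact K\"ahler variety of dimension $n\ge 2$ with $K_X\sim 0$.
\begin{enumerate}
\item $X$ is \emph{irreducible Calabi--Yau} if every quasi-\'etale cover $Y\to X$ has
$h^q(Y,\sO_Y)=0$ for $0<q<n$.
\item $X$ is \emph{irreducible symplectic} if $X_\reg$ carries a holomorphic symplectic form and,
for every quasi-\'etale cover $Y\to X$ and $0\le q\le n$, the number $h^q(Y,\sO_Y)$ is $1$ for even
$q$ and $0$ for odd $q$.
\end{enumerate}
\end{defn}

For canonical singularities $h^q(Y,\sO_Y)=h^0(Y,\Omega_Y^{[q]})$, so these are the notions of
\cite{GKP,DG,BGL}. For lc singularities the two numbers can differ, and Example~\ref{ex:quintic}
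shows that reflexive forms cannot be used. Our main result is the following.

\begin{thma}
Let $X$ be a compact K\"ahler variety with lc singularities and $K_X\equiv 0$. Let
$f\colon\sX\to\Delta$ be a flat proper holomorphic map onto the disk with $f^{-1}(0)\cong X$.
Suppose that
\begin{enumerate}
\item[(a)] $X$ is smooth in codimension two and $f^{-1}(t)$ is smooth for $t\neq 0$,
\end{enumerate}
or, more generally, that
\begin{enumerate}
\item[(b)] $f^{-1}(t)$ is klt for $t\neq0$, and $f$ is locally trivial at all points of $X$ outside
an analytic subset of codimension at least three in $X$.
\end{enumerate}
Then there is a quasi-\'etale cover
\[
T\times\prod_{i\in I}Y_i\times\prod_{j\in J}Z_j\longrightarrow X,
\]
where $T$ is a complex torus, the $Y_i$ are irreducible Calabi--Yau varieties with Gorenstein lc
singularities, and the $Z_j$ are irreducible symplectic varieties with canonical singularities. The
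smooth loci of the $Y_i$ and of the $Z_j$ are simply connected.
\end{thma}

\begin{rem}
Case (a) is \cite[Theorem A]{DG} with klt weakened to lc, with $X$ K\"ahler instead of projective,
and with no projectivity or K\"ahler assumption on the smoothing. The only decomposition theorem
used in its proof is that of \cite{Bea}. Case (b) contains the klt theorem of \cite{HP,BGL,FGSW} as
the case of a constant family. We use that theorem as an input and do not reprove it. If $X$ is
projective, so are all the factors.
\end{rem}

Without any assumption in codimension two, the whole family still splits. We call $f$ \emph{weakly
K\"ahler} if $\sX$ has a smooth Hermitian form whose restriction to each fiber is a K\"ahler form.
Projective and K\"ahler morphisms have this property.

\begin{thmb}
Let $f\colon\sX\to\Delta$ be flat, proper and weakly K\"ahler, with $\sX$ normal and $K_\sX$
$\Q$-Cartier. Suppose that $X=f^{-1}(0)$ is an lc variety with $K_X\equiv0$, and that the other
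fibers are klt. After shrinking $\Delta$ and making a base change $t\mapsto t^k$, there is a finite
morphism from a fiber product of flat families over $\Delta$,
\[
\sT\times_\Delta\prod_{i\in I}\sY_i\times_\Delta\prod_{j\in J}\sZ_j\longrightarrow\sX,
\]
which is a quasi-\'etale cover on every fiber and has the following properties.
\begin{enumerate}
\item All fibers of $\sT$, including the central one, are complex tori.
\item For $t\ne0$ the fibers of $\sY_i$ (resp.\ $\sZ_j$) are irreducible Calabi--Yau (resp.\
symplectic) varieties with canonical singularities and simply connected smooth locus.
\item The central fibers $Y_i$ and $Z_j$ are simply connected, Gorenstein and lc, with trivial
canonical class. They have the same numbers $h^q(\sO)$ as the nearby fibers, and $(Z_j)_\reg$
carries a holomorphic symplectic form.
\end{enumerate}
\end{thmb}

In the klt case the hypothesis on codimension two in \cite{DG} turned out to be unnecessary. It is
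therefore natural to ask whether every smoothable lc variety with $K_X\equiv0$ is
\emph{decomposable}, that is, has a quasi-\'etale cover which is a product of a torus and of
irreducible Calabi--Yau and symplectic varieties. The answer is no. In fact each of the three
hypotheses in case (a) of Theorem~A is needed.

\begin{thmc}
Each of the following classes contains normal projective varieties with $K_X\sim0$ that are not
decomposable.
\begin{enumerate}
\item Varieties with lc hypersurface singularities and a projective smoothing, in every dimension
$n\ge3$. For $n\ge5$ one can require that only $A_1$ singularities occur in codimension two.
\item Varieties with lc hypersurface singularities that are smooth in codimension two, in every
dimension $n\ge4$.
\item Fourfolds with a single singular point and a projective smoothing.
\end{enumerate}
\end{thmc}

The central step is to show that an lc limit of products is a product. This was proved for
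projective smoothings of klt varieties in \cite[Proposition 6.1]{DG}, and for locally trivial
families of klt varieties in \cite[Sections 5--8]{BGL}. Smooth limits that are not assumed K\"ahler
are studied in \cite{Li,LS}, and the canonically polarized case in \cite{BHPS}. As in \cite{BGL}, we
first extend the two foliations and then the product structure, but we use no K\"ahler--Einstein
metric on the central fiber. If the limit foliations were not transverse, the mass of a relative
volume form would grow at least like $|t|^{-2}$, which inversion of adjunction forbids. This is an
analytic counterpart of the product formula for essential skeleta \cite{BrM}. We then encode the
product structure in an involution of $\sX\times_\Delta\sX$, and extend it across $t=0$ using the
equality case of the Brunn--Minkowski inequality. To pass from Theorem~B to Theorem~A we use Morse
theory. It replaces the deformation of covers in \cite[Section 7]{DG}, which requires a depth
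condition that covers of lc varieties need not satisfy.

\subsection*{Structure of the paper}
Section~\ref{sec:basic} fixes notation and recalls the klt theorem. Section~\ref{sec:forms} deals
with K\"ahler forms, volume forms and cohomology in a degeneration. Limits of products are treated
in Section~\ref{sec:products}, and the topology of the smooth loci in Section~\ref{sec:top}.
Theorem~B is proved in Section~\ref{sec:B} and Theorem~A in Section~\ref{sec:A}.
Section~\ref{sec:ex} contains the examples and the proof of Theorem~C.

\section{Conventions and basic facts}\label{sec:basic}

\subsection{Varieties and covers}
A variety is a reduced and irreducible complex space. We write $K_V\equiv0$ if $K_V$ is $\Q$-Cartier
and $c_1(K_V)=0$ in $H^2(V,\R)$; for projective $V$ this is numerical triviality. A quasi-\'etale
cover is a finite surjective morphism of normal varieties that is \'etale in codimension one. By
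purity and the Grauert--Remmert theorem, the quasi-\'etale covers of $V$ correspond to the subgroups
of finite index of $\pi_1(V_\reg)$. The klt and lc properties are invariant under such covers. Klt
singularities are rational, hence Cohen--Macaulay.

Resolutions are compositions of blow-ups, so a resolution of a compact K\"ahler variety is K\"ahler.
If $V$ has rational singularities, reflexive forms extend to any resolution
\cite[Corollary 1.8]{KS}. If $V$ is also compact K\"ahler, they are therefore closed, and
$h^0(V,\Omega_V^{[q]})=h^q(V,\sO_V)$. For a holomorphic $p$-form we put
$|\alpha|^2=i^{p^2}\alpha\wedge\bar\alpha$. Integrals are taken over smooth loci.

\subsection{The klt decomposition theorem}
We call $V$ \emph{split} if it is a product of a complex torus, possibly a point, and of irreducible
Calabi--Yau or symplectic varieties with canonical singularities and simply connected smooth locus.

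\begin{thm}[\cite{Bea,HP,BGL,FGSW}]\label{thm:klt}
Every compact K\"ahler klt variety with $K\equiv0$ has a split quasi-\'etale cover.
\end{thm}

Apart from simple connectedness this is \cite[Theorem A]{BGL}. It remains to know that
$\pi_1(V_\reg)$ is finite for an irreducible factor $V$. By \cite[Theorem B]{BGL}, $V$ deforms to a
projective variety $V'$ in a locally trivial, hence topologically trivial, family. So all
quasi-\'etale covers of $V'$ have $b_1=0$, and $\pi_1(V_\reg)\cong\pi_1(V'_\reg)$ is finite by
\cite[Theorem 1.3]{FGSW}. This reduction is pointed out in \cite[Section 9.1]{Gue}.

\begin{fact}\label{fact:end}
Let $V=T\times V_1\times\dots\times V_r$ be split and $g=\dim T$. The $V_i$ have no reflexive
$1$-forms and no vector fields, and their tangent sheaves are stable \cite{GGK,CGGN}. Hence
$\End(T_V)=M_g(\C)\times\C^r$. Every central idempotent of this algebra is thus the projector
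attached to a decomposition $V=V'\times V''$ into split varieties, one of which has simply connected
smooth locus. A resolution of that factor has $b_1=0$. So every class in
$H^2(\wt V'\times\wt V'',\R)$ is a sum of pull-backs from the resolutions $\wt V'$ and $\wt V''$.
\end{fact}

\subsection{Families}
A \emph{family} is a flat proper holomorphic map $f\colon\sX\to\Delta$ with normal connected fibers
$X_t$. Then $\sX$ is normal. We write $X=X_0$ and $n=\dim X$, and we let $U\subset\sX$ be the smooth
locus of $f$, so that $U_t=(X_t)_\reg$. We shrink $\Delta$ around $0$ whenever convenient. In
particular we assume the following, which is standard stratification theory.

\begin{fact}\label{fact:top}
The map $f$ has a section $s\colon\Delta\to U$, the space $\sX$ retracts by deformation onto $X$,
and the pair $(\sX,U)$ is a topological fiber bundle over $\Delta^*$. Each $U_t$ has the homotopy
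type of a finite complex. For $t\ne0$ we have $\pi_1(U\smallsetminus X)=\pi_1(U_t)\rtimes\Z$, where
$\Z$ is generated by a loop in $s(\Delta^*)$.
\end{fact}

\begin{fact}\label{fact:bc}
Let $\sG$ be a reflexive sheaf on $\sX$. For $t$ outside a discrete set, $\sG|_{X_t}$ is reflexive
and $H^0(X_t,\sG|_{X_t})$ is the fiber at $t$ of the vector bundle $f_*\sG$. Indeed, $\sG$ is
locally the kernel of a map of free sheaves, and this persists on fibers along which the cokernel is
flat over $\Delta$. The second assertion is Grauert's base change theorem.
\end{fact}

A \emph{relative $p$-form} is a section of $\Omega^p_{U/\Delta}$ on $U$, or equivalently a section
of the vector bundle $\sF^p=f_*\Omega^{[p]}_{\sX/\Delta}$. If it vanishes on $U_{t_0}$, it is
divisible by $t-t_0$. So a nowhere vanishing section of $\sF^p$ has non-zero restriction to every
$U_t$, including $U_0$.

The map $f$ is \emph{locally trivial} at $x\in X$ if $(\sX,x)\cong(X,x)\times(\Delta,0)$ over
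$\Delta$. Equivalently, there is a holomorphic vector field $\xi$ on $\sX$ near $x$ with $\xi(t)=1$.
The points of $X$ where this fails form an analytic subset $\Sigma(f)$ of the singular locus. We
denote its codimension in $X$ by $c(f)$, with $c(f)=\infty$ if it is empty.

If $f$ is weakly K\"ahler, $\omega$ denotes a Hermitian form as in the definition. The fibers form a
continuous family of cycles, so $v(t)=\int_{X_t}\omega^n$ is continuous and positive \cite{BaM}.

\subsection{Degenerations}
\begin{defn}
A \emph{degeneration} is a family such that $K_\sX$ is $\Q$-Cartier, $X$ is lc with $K_X\equiv0$,
and $X_t$ is klt for $t\neq0$.
\end{defn}

\begin{lemma}\label{lem:klt}
In a degeneration, $K_{X_t}\equiv0$ for all $t$, the pair $(\sX,X)$ is lc, and $\sX$ is klt. In
particular all fibers are Cohen--Macaulay.
\end{lemma}

\begin{proof}
The first claim holds because $\sX$ retracts onto $X$. By Kawakita's inversion of adjunction, in the
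analytic form \cite[Theorem 1.1]{Fjn}, each pair $(\sX,X_t)$ is lc. Hence no lc center of $\sX$ lies
in a fiber. An lc center dominating $\Delta$ would prevent the general fiber from being klt, as one
sees by restricting a log resolution to it.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $f$ be a weakly K\"ahler degeneration, and let $\pi'$ be a subgroup of finite index of
$\pi=\pi_1(U_t)$, $t\ne0$. After a base change there are a weakly K\"ahler degeneration
$f'\colon\sX'\to\Delta$ with $c(f')\ge c(f)$ and a finite morphism $\sX'\to\sX$ that is a
quasi-\'etale cover on every fiber. Over $\Delta^*$ these are the covers defined by $\pi'$ and its
parallel transports.
\end{lemma}

\begin{proof}
A base change of a degeneration is a degeneration. Let $\rho$ be the permutation representation of
$\pi$ on $\pi/\pi'$. Since $\pi$ is finitely generated, it has finitely many homomorphisms to a
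given finite group, so a power of the monodromy fixes $\rho$. After a base change, $\rho$ thus
extends to $\pi\rtimes\Z$ with $\Z$ acting trivially. The generator of $\Z$ is a meridian of the
connected divisor $U_0\subset U$. We obtain an \'etale cover of $U$, and hence a quasi-\'etale cover
$\sX'\to\sX$.

By Lemma~\ref{lem:klt}, $\sX'$ is klt. Its fibers are therefore Cohen--Macaulay. They are smooth in
codimension one, hence normal. They are connected for $t\ne0$ by construction, and for $t=0$ by
Stein factorization. So $f'$ is a degeneration. Local trivializations lift to quasi-\'etale covers,
which gives $c(f')\ge c(f)$.

Finally, let $\gamma$ be the finite map from $\sX'$ to the original total space. Cover that space by
open sets $O_a$ with embeddings $(\gamma,w_a)\colon\gamma^{-1}(O_a)\to O_a\times\C^{k_a}$, take a
partition of unity $(\chi_a)$, and put $\psi=\sum(\chi_a\circ\gamma)|w_a|^2$. Then $dd^c\psi$ is
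positive on the kernel of $d\gamma$. For small $\varepsilon>0$, the form
$\gamma^*\omega+\varepsilon dd^c\psi$ shows that $f'$ is weakly K\"ahler.
\end{proof}

\section{K\"ahler forms and volume forms in a degeneration}\label{sec:forms}

\subsection{K\"ahler forms}
The next lemma adapts an argument of Namikawa \cite{Nam} for rational singularities.

\begin{lemma}\label{lem:H2}
Let $V$ be a normal Cohen--Macaulay compact K\"ahler variety whose singularities are rational
outside a subset of codimension at least three. Then $H^2(V,\R)\to H^2(V,\sO_V)$ is surjective and
$H^2(V,\C)\to H^2(V_\reg,\C)$ is injective. If $V$ has rational singularities, the image of the
second map contains the class of every reflexive $2$-form.
\end{lemma}

\begin{proof}
Let $\mu\colon\wt V\to V$ be a resolution that is an isomorphism over $V_\reg$. Duality and the
Grauert--Riemenschneider theorem give
\[
R^1\mu_*\sO_{\wt V}\cong\mathscr Ext^1(\mu_*\omega_{\wt V},\omega_V)
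\cong\mathscr Ext^2(\omega_V/\mu_*\omega_{\wt V},\omega_V).
\]
This sheaf is zero, because $\omega_V/\mu_*\omega_{\wt V}$ is supported in codimension at least
three. The exponential sequence then gives $R^1\mu_*\Z=0$. By the Leray spectral sequence, $\mu^*$
is injective on $H^2(V,\sO_V)$ and on $H^2(V,\C)$. Moreover, a class in $H^2(\wt V,\C)$ comes from
$V$ if it vanishes on all fibers of $\mu$.

Let $\eta\in H^2(V,\sO_V)$, and write $\mu^*\eta=[\bar\beta]$ with $\beta$ a holomorphic $2$-form on
$\wt V$. Let $F$ be a reduced fiber of $\mu$, with resolution $\wt F$. The pull-back of $\eta$ to
$\wt F$ is zero, hence so is that of $\beta$. Thus $[\beta]|_F$ lies in $F^2\cap W_1$ for the mixed
Hodge structure on $H^2(F,\C)$, and this intersection is zero. So $[\beta]$ comes from $V$, and the
real class $[\beta+\bar\beta]$ maps to $\eta$. If $V$ has rational singularities, every holomorphic
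$2$-form on $\wt V$ arises in this way.

If $a\in H^2(V,\Q)$ vanishes on $V_\reg$, then $\mu^*a$ is the class of an exceptional $\Q$-divisor
that is numerically trivial over $V$. This divisor is zero by the negativity lemma, so $a=0$.
\end{proof}

\begin{prop}\label{prop:kahler}
Let $f$ be a degeneration. If $X$ is K\"ahler and has rational singularities outside a subset of
codimension at least three, then $f$ is weakly K\"ahler.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:klt} and~\ref{lem:H2}, the map $H^2(X,\R)\to H^2(X,\sO_X)$ is surjective. For a
flat proper map with a K\"ahler fiber satisfying this condition, Bingener's theorem
\cite[Theorem 6.3]{Bin} provides smooth functions $\varphi_a$ on an open cover of a neighborhood of
that fiber, which are strictly plurisubharmonic along the fibers and whose differences are
pluriharmonic on the fibers. Take $\omega=\sum\chi_a\,dd^c\varphi_a+C\,dd^c|t|^2$, where $(\chi_a)$
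is a partition of unity and $C\gg0$.
\end{proof}

\subsection{Volume forms}
Part (2) of the following lemma is the main use of the lc hypothesis.

\begin{lemma}\label{lem:volume}
Let $f$ be a weakly K\"ahler degeneration with $K_{X_t}\sim0$ for $t\neq0$.
\begin{enumerate}
\item There is a relative $n$-form $\Omega$ without zeros on $U$. In particular $\sX$ and $X$ are
Gorenstein with trivial canonical class.
\item If a relative $n$-form $\theta$ satisfies $\liminf_{t\to0}\int_{X_t}|\theta|^2>0$, then it has
no zeros on $U$, after shrinking $\Delta$.
\item If $\alpha$ is a nowhere vanishing section of $\sF^p$, then
$I_\alpha(t):=\int_{X_t}|\alpha|^2\wedge\omega^{n-p}$ satisfies $\liminf_{t\to0}I_\alpha(t)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Omega$ generate the line bundle $\sF^n$. It is non-zero on each fiber, so it has no zeros
on $U_t$ for $t\ne0$. Its zero divisor is then strictly contained in the irreducible divisor $U_0$,
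hence empty.

(2) Write $\theta=h(t)\Omega$ and $J(t)=\int_{X_t}|\Omega|^2$. Since $\sX$ is klt,
$|\Omega\wedge dt|^2$ is locally integrable on $\sX$. By Fubini's theorem, $J$ is integrable near
$0\in\Delta$. If $h(0)=0$, the assumption gives $J(t)\ge\delta|t|^{-2}$ near $0$ for some
$\delta>0$, a contradiction.

(3) The integrand is non-negative, and it is not identically zero on $U_0$. It suffices to integrate
over a relatively compact product chart of $U\to\Delta$.
\end{proof}

\subsection{Cohomology}
For projective families the next statement is contained in \cite{KK}. The proof follows the method
of Du Bois and Jarraud \cite{DJ}.

\begin{prop}\label{prop:coh}
In the setting of Lemma~\ref{lem:volume}, $h^q(X_t,\sO_{X_t})$ is constant near $t=0$ for all $q$.
\end{prop}

\begin{proof}
Let $\mu\colon\wt\sX\to\sX$ be a log resolution of $(\sX,X)$. Put $g=f\circ\mu$,
$E=(\mu^*X)_{\mathrm{red}}$ and $\sO=\sO_{\wt\sX}$. As $\sX$ has rational singularities,
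$R^qf_*\sO_\sX=R^qg_*\sO$. It is enough to show that $t$ acts injectively on the stalks at $0$ of
all these sheaves. Factor multiplication by $t$ as
\[
\sO\xrightarrow{\ t\ }\sO(-E)\hookrightarrow\sO.
\]

The components of $E$ are compact K\"ahler manifolds, so $H^q(E,\C)\to H^q(E,\sO_E)$ is surjective
for all $q$. This map factors through $(R^qg_*\sO)_0$, because $H^q(E,\C)=(R^qg_*\C)_0$. By the long
exact sequence, the second arrow is injective on all $R^qg_*$.

By Lemma~\ref{lem:klt}, the form $\mu^*(\Omega\wedge dt/t)$ has at most simple poles along $E$ and
no other poles. It defines a map $\sO(-E)\to\omega_{\wt\sX}$. Compose it with the first arrow and
apply $R\mu_*$. The result is the isomorphism $\sO_\sX\to\omega_\sX$ given by $\Omega\wedge dt$.
Hence the first arrow is also injective on all $R^qg_*$.
\end{proof}

\section{Limits of products}\label{sec:products}

\subsection{Limits of automorphisms}
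Studying limits of isomorphisms through their graphs goes back to Matsusaka and Mumford \cite{MM};
see Fujiki \cite{Fjk} for the K\"ahler case. We need the following variant.

\begin{lemma}\label{lem:aut}
Let $\sW\to\Delta$ be a weakly K\"ahler family of relative dimension $N$, and put
$w(t)=\int_{W_t}\omega^N$. For each $t\ne0$ let $\tau_t$ be an automorphism of $W_t$ with
\begin{equation}\label{eq:graph}
\int_{W_t}(\omega+\tau_t^*\omega)^N=2^Nw(t).
\end{equation}
Let $O\subset\sW$ be an open set isomorphic over $\Delta$ to the product of a polydisk with
$\Delta$. Suppose that an automorphism $\tau_O$ of $O$ over $\Delta$ agrees with $\tau_t$ on $O_t$
for all $t\ne0$. Then there is a holomorphic map $\tau\colon\sW\to\sW$ that restricts to $\tau_t$
for all $t\neq0$.
\end{lemma}

\begin{proof}
Let $t_k\ne0$ converge to any $t_0\in\Delta$. By \eqref{eq:graph} the graph of $\tau_{t_k}$ has
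volume $2^Nw(t_k)$. By Bishop's theorem (see \cite{BaM}), a subsequence of these graphs converges to
an effective $N$-cycle of volume $2^Nw(t_0)$ on $W_{t_0}\times W_{t_0}$, and the supports converge
as well. Some component $\Gamma$ of this cycle contains the graph of $\tau_O$ on $O_{t_0}$. Both
projections $p_1,p_2\colon\Gamma\to W_{t_0}$ are therefore generically finite and surjective.

Let $a_i$ be the class of $p_i^*\omega$ on a resolution $\wt\Gamma$. It is nef and big, and
$a_i^N=(\deg p_i)\,w(t_0)$. For nef and big classes on a compact K\"ahler manifold one has
\[
\big((a_1+a_2)^N\big)^{1/N}\ge(a_1^N)^{1/N}+(a_2^N)^{1/N},
\]
with equality only if the classes are proportional \cite{FX}. So $\Gamma$ alone has volume at least
$2^Nw(t_0)$. It follows that $\Gamma$ is the whole limit cycle, that $\deg p_1=\deg p_2=1$, and that
$a_1=a_2$.

Suppose that $p_1$ contracts a subvariety $S$ of positive dimension to a point. Choose a subvariety
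$\wt S\subset\wt\Gamma$ mapping onto $S$, of dimension $d$ say, and a K\"ahler class $\kappa$ on
$\wt\Gamma$. As $p_2$ is injective on $S$, we get
$a_1\cdot\kappa^{d-1}\cdot\wt S=0<a_2\cdot\kappa^{d-1}\cdot\wt S$, which is absurd. Thus $p_1$ is
finite, and so is $p_2$. Since $W_{t_0}$ is normal, $\Gamma$ is the graph of an automorphism.

This automorphism agrees with $\tau_O$ on $O_{t_0}$. So it does not depend on the subsequence or on
the sequence, and it equals $\tau_{t_0}$ if $t_0\ne0$. We obtain a continuous map
$\tau\colon\sW\to\sW$ that is holomorphic on $O$ and on every fiber.

It remains to use the following form of Hartogs' lemma. Let $B$ be a ball, $B'\subset B$ a non-empty
open set, and $D$ a disk. If $u(z,t)$ is continuous on $B\times D$, holomorphic in $z$, and
holomorphic on $B'\times D$, then it is holomorphic. Indeed, the integral of $u(z,t)\,dt$ around a
triangle in $D$ is holomorphic in $z$ and vanishes on $B'$, so Morera's theorem applies.
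Consequently the open set where $\tau$ is holomorphic meets each connected manifold $(W_t)_\reg$ in
a non-empty closed subset. It therefore contains the smooth locus of $\sW\to\Delta$. Since $\sW$ is
normal and $\tau$ is continuous, $\tau$ is holomorphic.
\end{proof}

\subsection{Extending a product decomposition}
Put $\sE=f_*\mathscr End(T_{\sX/\Delta})$. By Fact~\ref{fact:bc} we may assume that its fiber at
every $t\ne0$ is $\End(T_{X_t})$.

\begin{prop}\label{prop:product}
Let $f$ be a weakly K\"ahler degeneration whose fibers over $\Delta^*$ are split. Let $e$ be a
meromorphic section of $\sE$, holomorphic on $\Delta^*$, whose values are central idempotents. Let
$X_t=X_t'\times X_t''$ be the decomposition given by $e(t)$ for $t\neq0$. Then these decompositions
come from an isomorphism $\sX\cong\sX'\times_\Delta\sX''$, where $f'\colon\sX'\to\Delta$ and
$f''\colon\sX''\to\Delta$ are weakly K\"ahler degenerations with $c(f'),c(f'')\ge c(f)$.
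\end{prop}

\begin{proof}
\emph{Step 1: the foliations stay transverse.} The dimension $p$ of $X_t'$ is the trace of $e(t)$,
so it is constant. Pulling back forms by $e$ gives a meromorphic endomorphism of $\sF^p$. Its image
at $t\ne0$ is the line spanned by the volume form of $X_t'$. Let $\alpha$ generate the line
subbundle of $\sF^p$ that extends this image over $0$. Define a section $\beta$ of $\sF^{n-p}$ in
the same way from $1-e$.

Let $v'$ and $v''$ be the integrals of $\omega^p$ and $\omega^{n-p}$ over the slices
$X_t'\times\{x''\}$ and $\{x'\}\times X_t''$. By Fubini's theorem and Fact~\ref{fact:end},
\[
I_\alpha(t)=v''\int_{X_t'}|\alpha|^2,\qquad I_\beta(t)=v'\int_{X_t''}|\beta|^2,\qquad
v(t)=\binom np v'v''.
\]
Therefore
\[
\int_{X_t}|\alpha\wedge\beta|^2=\binom np\frac{I_\alpha(t)I_\beta(t)}{v(t)}.
\]
By parts (3) and (2) of Lemma~\ref{lem:volume}, $\alpha\wedge\beta$ has no zeros on $U$. The forms
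$\alpha$ and $\beta$ are pointwise decomposable over $\Delta^*$, hence on $U$. Their kernels are
thus complementary subbundles of $T_{U/\Delta}$, and they are involutive by continuity. By the
Frobenius theorem, after shrinking $\Delta$ there is a polydisk chart $(z',z'',t)$ of $U$ over
$\Delta$ in which, for $t\ne0$, the projection to $X_t'$ depends only on $z'$ and the projection to
$X_t''$ only on $z''$.

\emph{Step 2: the exchange involution extends.} Let $\sW=\sX\times_\Delta\sX$, with the sum of the
two pull-backs of $\omega$. For $t\ne0$ define
\[
\tau_t\big((x',x''),(y',y'')\big)=\big((x',y''),(y',x'')\big).
\]
This involution lifts to the resolution $(\wt X_t'\times\wt X_t'')^2$, where it preserves the class
of the pulled back K\"ahler form by Fact~\ref{fact:end}. So \eqref{eq:graph} holds. On the fiber
square of the chart of Step~1, $\tau_t$ exchanges the two copies of $z''$. By Lemma~\ref{lem:aut},
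the $\tau_t$ extend to a holomorphic map $\tau$. Its first component is a holomorphic map
$m\colon\sX\times_\Delta\sX\to\sX$ with $m(x,y)=(x',y'')$ over $\Delta^*$.

\emph{Step 3: the product.} With the section $s$, put $r'(x)=m(x,s)$ and $r''(x)=m(s,x)$. The
identities
\begin{gather*}
r'\circ r'=r',\qquad r''\circ r''=r'',\qquad m(r'(x),r''(x))=x,\\
r'(m(x,y))=r'(x),\qquad r''(m(x,y))=r''(y)
\end{gather*}
hold over $\Delta^*$, hence everywhere, since $\sX$ and $\sW$ are varieties. Let $\sX'$ and $\sX''$
be the closed subspaces of $\sX$ defined by $r'=\mathrm{id}$ and $r''=\mathrm{id}$. Then
$(r',r'')\colon\sX\to\sX'\times_\Delta\sX''$ is an isomorphism with inverse $m$.

Since $\sX'$ and $\sX''$ are retracts of $\sX$ over $\Delta$, their local rings embed in those of
$\sX$, and likewise on each fiber. So they are flat over $\Delta$ with reduced connected fibers.
They are weakly K\"ahler as subspaces of $\sX$. Near a point $(x',x'')$ such that $f''$ is smooth at
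$x''$, the space $\sX$ is the product of $\sX'$ with a ball. It follows that $f'$ is a degeneration.
If a vector field near such a point satisfies $\xi(t)=1$, so does its component along $\sX'$,
restricted to a slice. Hence $\Sigma(f')\times(X_0'')_\reg\subset\Sigma(f)$, and $c(f')\ge c(f)$.
The same arguments apply to $f''$.
\end{proof}

\section{Topology of the smooth locus}\label{sec:top}

In this section $f$ is any family, $\Sigma=\Sigma(f)$ and $c=c(f)\ge2$. The following is a theorem
of Lefschetz type. Its proof uses the Morse-theoretic method of Andreotti and Frankel \cite{AF};
compare \cite[Part II]{GM}.

\begin{prop}\label{prop:morse}
Every neighborhood $N$ of $\Sigma$ in $\sX$ contains an open neighborhood $N'$ with the following
property. For every $t$ there is a set $M_t$ with
$U_t\smallsetminus N\subset M_t\subset U_t\smallsetminus N'$ such that the pair $(U_t,M_t)$ is
$(c-1)$-connected.
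\end{prop}

\begin{proof}
We may assume that $\Sigma$ is non-empty, of dimension $d=n-c$. A compact analytic subset of
dimension $d$ has a basis of strongly $(d+1)$-complete neighborhoods \cite[Theorems 1 and 2]{Dem}.
So after shrinking $N$ we have a smooth exhaustion function $\psi$ on $N$ which, in local
embeddings, is the restriction of a function whose Levi form has at most $d$ non-positive
eigenvalues. Normalize it so that $\psi<0$ on $\Sigma$, and put $N'=\{\psi<0\}$.

Fix $t$. Take a log resolution $\wt X_t\to X_t$ that is an isomorphism over $U_t$, and an effective
divisor $D$ with support $\wt X_t\smallsetminus U_t$ such that $-D$ is relatively ample. For a
suitable metric on $\sO(D)$, the function $\varphi=\log|s_D|^2$ satisfies $dd^c\varphi\ge-\eta$ on
$U_t$, where $\eta$ is a Hermitian form on $X_t$. Choose $a>0$ that is a regular value of $\psi$ on
$\wt X_t$ and on every stratum of $D$. Put
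\[
K=U_t\cap\{\psi\le a\},\qquad M_t=U_t\smallsetminus\{\psi<a\}.
\]
It suffices to show that $(K,\partial K)$ is $(c-1)$-connected.

For small $\varepsilon>0$, the function $\chi=\psi+\varepsilon\varphi$ on $K$ has three properties.
\begin{enumerate}
\item[(i)] The sets $\{\chi\ge b\}$ are compact.
\item[(ii)] The Levi form of $\chi$ has at least $c$ positive eigenvalues at each point.
\item[(iii)] There is a vector field $\xi$ along $\partial K$ with $\xi\psi>0$ and $\xi\chi>0$.
\end{enumerate}
Property (i) is clear. For (ii), the compactness of $X_t\cap\{\psi\le a\}$ gives $\delta>0$ such
that $dd^c\psi\ge\delta\eta$ on a subspace of codimension at most $d$ of each tangent space. For
(iii), the choice of $a$ provides, near each point of the level $\{\psi=a\}$ in $\wt X_t$, a vector
field that increases $\psi$ and annihilates the local coordinates defining $D$. Gluing these fields,
we get $\xi$ with $\xi\psi\ge1$ and $\xi\varphi$ bounded.

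Perturb $\chi$ to a Morse function with the same properties, and choose a Riemannian metric for
which its gradient points outward along $\partial K$. By (i), every ascending gradient line either
converges to a critical point or reaches $\partial K$ in finite time. By (ii), the real Hessian at a
critical point has at least $c$ positive eigenvalues. So the points on lines of the first kind form
a countable union of submanifolds of real codimension at least $c$. A map
$(D^k,\partial D^k)\to(K,\partial K)$ with $k<c$ can be perturbed to avoid them. The exit time is
then continuous on its image, and the flow pushes the map into $\partial K$.
\end{proof}

To compare with the central fiber, glue local real holomorphic lifts of
$\partial/\partial(\operatorname{Re}t)$ by a smooth partition of unity near
$X\smallsetminus\Sigma$. In local embeddings the resulting field is a smooth combination of
holomorphic fields that preserve the ideals of $\sX$ and of $\sX\smallsetminus U$. Its flow
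therefore preserves $\sX$ and $U$. For a relatively compact open subset
$C\subset X\smallsetminus\Sigma$ and small real $t\ge0$, we obtain open embeddings
$\Phi_t\colon C\to X_t$ with $\Phi_t(C_\reg)=\Phi_t(C)\cap U_t$.

\begin{cor}\label{cor:top}
\begin{enumerate}
\item If $C$ is large enough and $t>0$ is small, then
$(\Phi_t)_*\colon H_k(C_\reg,\Z)\to H_k(U_t,\Z)$ is surjective for $k<c$.
\item If $c\ge3$ and $U_t$ is simply connected for $t\ne0$, then $X_\reg$ is simply connected.
\end{enumerate}
\end{cor}

\begin{proof}
Let $N$, $N'$ and $M_t$ be as in Proposition~\ref{prop:morse}, and let $C$ contain the compact set
$X\smallsetminus N'$. Flowing backwards, we see that $X_t\smallsetminus N'\subset\Phi_t(C)$ for
small $t>0$. Hence $M_t\subset\Phi_t(C_\reg)$, which proves (1).

For (2), let $\gamma$ be a loop in $X_\reg$, and choose $N$ with closure disjoint from $\gamma$. For
small $t>0$ the loop $\Phi_t\circ\gamma$ lies in $M_t$, which is simply connected because $c\ge3$.
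So $\gamma$ is null-homotopic in $C_\reg$.
\end{proof}

\section{The decomposition of a degeneration}\label{sec:B}

\subsection{Reduction to split fibers}

\begin{lemma}\label{lem:split}
A weakly K\"ahler degeneration has a cover as in Lemma~\ref{lem:cover} all of whose fibers over
$\Delta^*$ are split.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:klt} and Lemma~\ref{lem:cover} we may assume that
$\pi=\pi_1(U_t)\cong\Z^{2g}$. Fix $t\neq0$ and a split cover $T\times Y\to X_t$, where $T$ is the
torus factor. Then $\dim T=g$. As $\pi$ is abelian, the cover is Galois and its group acts trivially
on $H_1(T,\Z)$. The group thus fixes the $1$-forms of $T\times Y$ and, by duality, its vector
fields. Hence $H^0(X_t,T_{X_t})\cong\C^g$ is dual to $H^0(X_t,\Omega_{X_t}^{[1]})$, and
$X_t=(\C^g\times Y)/\pi$ for an action of the form
\[
\gamma\cdot(z,y)=\big(z+\lambda_t(\gamma),\rho_t(\gamma)y\big).
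\]
Here $\lambda_t$ is the period map, which embeds $\pi$ as a lattice, and $\rho_t$ has finite image.
The time-one flow $\exp\lambda_t(\gamma)$ on $X_t$ is induced by
$(z,y)\mapsto(z+\lambda_t(\gamma),y)$. It is the identity if and only if $\rho_t(\gamma)=1$. In
particular it has finite order.

By Fact~\ref{fact:bc} we may assume that the vector fields and the $1$-forms on the fibers form dual
vector bundles over $\Delta^*$. Periods are holomorphic, so $\lambda_t(\gamma)$ is a holomorphic
section over the universal cover of $\Delta^*$, and $\exp\lambda_t(\gamma)$ is an automorphism of
the pulled back family. Some power of it is the identity on uncountably many fibers, hence
everywhere. As $\pi$ is finitely generated, there is $k\ge1$ with $\rho_t(k\pi)=1$ for all $t\neq0$.
The cover of $X_t$ defined by $k\pi$ is then $(\C^g/\lambda_t(k\pi))\times Y$. Apply
Lemma~\ref{lem:cover} to $k\pi$.
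\end{proof}

\subsection{Limits of tori and of symplectic varieties}

\begin{prop}\label{prop:torus}
Let $f$ be a weakly K\"ahler degeneration. If $X_t$ is a complex torus for $t\neq0$, then so is $X$.
\end{prop}

\begin{proof}
Let $\alpha_1,\dots,\alpha_n$ be a basis of $\sF^1$, and let $H(t)$ be the Hermitian matrix with
entries $\int_{X_t}i\alpha_j\wedge\bar\alpha_k\wedge\omega^{n-1}$. The $\alpha_j$ are linearly
independent on $U_0$. Integrating over a chart as in Lemma~\ref{lem:volume}(3), we get
$\liminf_{t\to0}\det H(t)>0$. Replacing $\omega|_{X_t}$ by the flat form in its class, we compute
\[
\det H(t)=\frac{n!}{n^n}\,v(t)^{n-1}\int_{X_t}|\alpha_1\wedge\dots\wedge\alpha_n|^2.
\]
By Lemma~\ref{lem:volume}(2), the $\alpha_j$ form a frame of $\Omega^1_{X_\reg}$. They are closed by
continuity. The dual vector fields therefore commute, and they extend to $X$ by normality. They
define an action of $\C^n$ on $X$ whose orbits in $X_\reg$ are open. So $X_\reg\cong\C^n/\Lambda$
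for a discrete subgroup $\Lambda$.

Since the nearby fibers are smooth, $X\smallsetminus\Sigma(f)=X_\reg$. Apply
Corollary~\ref{cor:top}(1) to a large open set $C\subset\C^n/\Lambda$ with $H_1(C,\Z)=\Lambda$. It
shows that $\Lambda$ surjects onto $\Z^{2n}$. Thus $X_\reg$ is a compact torus and equals $X$.
\end{proof}

Part (2) of the next statement is in the spirit of the results of \cite{KLSV} on degenerations with
finite monodromy.

\begin{prop}\label{prop:symp}
Let $f$ be a weakly K\"ahler degeneration such that $X_t$ is irreducible symplectic for $t\ne0$.
\begin{enumerate}
\item The manifold $X_\reg$ carries a holomorphic symplectic form.
\item If $c(f)\ge3$, then $X$ has canonical singularities.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Write $n=2m$, and let $\sigma$ generate the line bundle $\sF^2$. For $t\neq0$, the Fujiki
relation states that the form $a\mapsto\int_{X_t}a^{2m}$ on $H^2(X_t,\R)$ is a multiple of the
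$m$-th power of a real quadratic form \cite[Section 5]{BL}. The polynomial
$\int_{X_t}(x\omega+\sigma+\bar\sigma)^{2m}$ is even in $x$, so it equals $v(t)(x^2+b)^m$ for some
$b\in\R$. Comparing coefficients gives
\[
m\,v(t)\,b=n(n-1)I_\sigma(t),\qquad v(t)\,b^m=\binom nm\int_{X_t}|\sigma^m|^2.
\]
By Lemma~\ref{lem:volume}, $\sigma^m$ has no zeros on $U$. The restriction of $\sigma$ to $U_0$ is
closed by continuity.

(2) Trivialize the pair $(X_t,U_t)$ topologically over a small real interval $(0,t_1]$. By
Corollary~\ref{cor:top}(1), $H_2(U_t,\Z)$ is generated by cycles $\Phi_t(\gamma_j)$, where the
$\gamma_j$ are finitely many fixed cycles in $X_\reg$. The periods of $\sigma$ over these cycles
converge as $t\to0$. So the class of $\sigma|_{U_t}$ converges in $H^2(U_{t_1},\C)$. By
Lemma~\ref{lem:H2}, it lies in the subspace $H^2(X_{t_1},\C)$. The cup product
$\int_{X_t}(\sigma\wedge\bar\sigma)^m$ is therefore bounded on $(0,t_1]$. Fatou's lemma gives
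$\int_X|\sigma^m|^2<\infty$. Hence the generator $\sigma^m$ of $\omega_X$ extends holomorphically to
any resolution, that is, $X$ has canonical singularities.
\end{proof}

\subsection{Proof of Theorem B}
By Lemma~\ref{lem:split} we may assume that the fibers over $\Delta^*$ are split. Let $\mathscr C$
be the center of the locally free sheaf of algebras $\sE$. After shrinking $\Delta$, its fiber at
$t\ne0$ is the center of $\End(T_{X_t})$. By Fact~\ref{fact:end} this is $\C^\ell$, where $\ell$ is
the number of factors of $X_t$, a torus of positive dimension counting as one factor. So the
analytic spectrum of $\mathscr C$ is a reduced curve, finite over $\Delta$ and \'etale over
$\Delta^*$. After a base change it is a trivial cover of $\Delta^*$. The central idempotents are
then bounded holomorphic functions on the punctured curve, hence meromorphic sections of $\sE$.

If $\ell\ge2$, apply Proposition~\ref{prop:product} to an idempotent other than $0$ and $1$. By
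induction on $\ell$, after further base changes $\sX$ is a fiber product of weakly K\"ahler
degenerations whose fibers over $\Delta^*$ are split with a single factor. By
Proposition~\ref{prop:coh}, the type of this factor does not depend on $t$. This gives (2), and
Proposition~\ref{prop:torus} gives (1).

Except for simple connectedness, (3) follows from Lemma~\ref{lem:volume}(1) and
Propositions~\ref{prop:coh} and~\ref{prop:symp}(1). Let $\sY$ be one of the $\sY_i$ or $\sZ_j$.
Since $\sY$ is normal, $\pi_1(\sY)$ is a quotient of the fundamental group of any dense Zariski open
subset. By Fact~\ref{fact:top} and (2), it is generated by a loop in $s(\Delta^*)$, and this loop
bounds a disk in $s(\Delta)$. As $\sY$ retracts onto its central fiber, that fiber is simply
connected. \qed

\begin{rem}\label{rem:c}
By Lemma~\ref{lem:cover} and Proposition~\ref{prop:product}, each factor $f'$ obtained in this proof
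is a weakly K\"ahler degeneration with $c(f')\ge c(f)$.
\end{rem}

\section{Proof of Theorem A}\label{sec:A}

We first check that the total space is $\Q$-Gorenstein. This use of Lefschetz theorems for local
Picard groups is due to Koll\'ar \cite{Kol}.

\begin{lemma}\label{lem:qgor}
Let $f$ be a family with $c(f)\ge3$ such that $K_{X_t}$ is $\Q$-Cartier for all $t$. Then $K_\sX$ is
$\Q$-Cartier, after shrinking $\Delta$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:bc}, there is $t\ne0$ such that $\omega_\sX^{[m]}|_{X_t}\cong\omega_{X_t}^{[m]}$
for all $m$. Choose $m\ge1$ such that $mK_{X_t}$ and $mK_X$ are Cartier. The analytic set $B$ where
$\omega_\sX^{[m]}$ is not invertible misses $X_t$, by Nakayama's lemma. Since $f$ is proper, we may
assume that $B\subset X$. Then $B\subset\Sigma(f)$.

Suppose that $x\in B$. Let $A$ be the localization of $\sO_{\sX,x}$ at a minimal prime of the ideal
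of $B$. It is an excellent normal local $\C$-algebra of dimension at least four, and $A/t$ is
normal, hence of depth at least two. Under these conditions, restriction from the punctured spectrum
of $A$ to that of $A/t$ is injective on Picard groups \cite[Theorem 0.1]{BdJ}. The sheaf
$\omega_\sX^{[m]}$ defines a line bundle on the former. Its restriction to the latter is trivial,
because $mK_X$ is Cartier. So the line bundle is trivial, and the reflexive module
$\omega_{\sX,x}^{[m]}\otimes A$ is free. This contradicts the choice of $A$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Assumption (a) implies (b), since $f$ is smooth along $X_\reg$. So $f$ is a family with $c(f)\ge3$,
and it is a degeneration by Lemma~\ref{lem:qgor}. At a point outside $\Sigma(f)$, the germ of $X$ is
isomorphic to a germ of a nearby fiber, so it is klt. By Proposition~\ref{prop:kahler}, $f$ is
weakly K\"ahler.

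Theorem~B now gives a quasi-\'etale cover $T\times\prod Y_i\times\prod Z_j\to X$, where $T$ is a
torus. By Remark~\ref{rem:c} and Corollary~\ref{cor:top}(2), the smooth loci of the $Y_i$ and of the
$Z_j$ are simply connected. These varieties therefore have no non-trivial quasi-\'etale covers, and
Theorem~B(3) shows that they satisfy Definition~\ref{def:irr}. Finally, the $Z_j$ have canonical
singularities by Proposition~\ref{prop:symp}(2).
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{An irreducible Calabi--Yau variety that is not klt}

\begin{exmp}\label{ex:quintic}
Let $f_1,f_3,f_5$ be general forms in $z=(z_1,z_2,z_3)$ of degrees $1,3,5$, and let
\[
X=\{f_5(z)+xy\,f_3(z)+x^2y^2f_1(z)=0\}\subset\bP^4.
\]
By Bertini's theorem, $X$ is smooth off the line $z=0$. On that line it is singular only at the two
points where $xy=0$. At $x=1$ the equation is weighted homogeneous of degree $5$ for the weights
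$(1,1,1,2)$ on $(z,y)$. The degree equals the sum of the weights, so this isolated singularity is lc
and not klt. The same holds at $y=1$. The variety $X$ deforms to smooth quintics, so it satisfies
assumption (a) of Theorem~A. By Corollary~\ref{cor:top}, $X_\reg$ is simply connected, and $X$ is
irreducible Calabi--Yau.

On the other hand, contracting a volume form with the vector field $x\partial_x-y\partial_y$ gives a
non-zero reflexive $2$-form. As $X$ has isolated singularities, it is not a product. So Theorem~A
would be false if Definition~\ref{def:irr} were stated with reflexive forms. The same vector field
shows that $T_X$ is not stable, in contrast with \cite[Theorem B]{DG}.
\end{exmp}

\subsection{Log canonical varieties that are not decomposable}
A subgroup of finite index in a product of groups contains a product of subgroups of finite index.
Hence a variety is decomposable if and only if any given quasi-\'etale cover of it is. Like the
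counterexamples of \cite{BFPT}, the varieties $X'$ below are fibered over a manifold with trivial
canonical class.

\begin{exmp}\label{ex:double}
Fix $N\ge1$ and $m\ge2$. Let $P\to\bP^N$ be the toric $\bP^m$-bundle with Cox coordinates
$u_0,\dots,u_N$ of class $H$, $x_1,\dots,x_m$ of class $\zeta-H$, and $z$ of class $\zeta$. The
classes $H$ and $\zeta$ are base point free. Put
\[
L=-K_{P/\bP^N}=(m+1)\zeta-mH,\qquad\text{so that}\qquad-K_P=(m+1)\zeta+(N+1-m)H.
\]
Let $\phi(u)$ be a general form of degree $2N+2$. Consider the section
\[
g=a(x)\,z^2+b(u,x)\,z+c(u,x)
\]
of $2L$, where $a,b,c$ are general of bidegrees $(0,2m)$, $(1,2m+1)$, $(2,2m+2)$ in $(u,x)$. Define
three double covers:
\[
B=\{y^2=\phi\}\to\bP^N,\qquad X'=\{w^2=g\}\to P_B:=B\times_{\bP^N}P,\qquad X=\{v^2=\phi g\}\to P.
\]
All three have trivial canonical class. The manifold $B$ is an elliptic curve if $N=1$, and is
simply connected otherwise. The map $X'\to X$ given by $v=yw$ is the quotient by
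$(y,w)\mapsto(-y,-w)$. This involution fixes a subset of codimension two, so the map is
quasi-\'etale.

\emph{Singularities.} Let $S=\{x=0\}\subset P_B$, so that $S\cong B$. By Bertini's theorem, the
divisor $G=\{g=0\}\subset P_B$ is smooth off $S$. Along $S$ it has multiplicity $2m$, and its
projectivized tangent cone $\{a=0\}$ is smooth. The blow-up $\mu$ of $S$, with exceptional divisor
$E$, is thus a log resolution, and
\[
\mu^*(K_{P_B}+\tfrac12G)=K+\tfrac12\wt G+E.
\]
So $X'$ is normal and lc, and its singular locus is a copy of $S$, of codimension $m$. Hence $X$ is
lc too. Away from the image of $S$, its branch divisor is a transverse union of two smooth divisors,
so it has only $A_1$ singularities there.

\emph{Covers.} The map $X'_\reg\to B\times\bP^{m-1}$ has the affine conics $w^2=az^2+bz+c$ as
fibers. They are reduced outside the set $\{a=b=0\}$, which has codimension two, and the general one
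is $\C^*$. By \cite[Lemma 1.5]{Nor}, the sequence
\[
\pi_1(\C^*)\to\pi_1(X'_\reg)\to\pi_1(B)\to1
\]
is exact. The generator of $\pi_1(\C^*)$ is the vanishing cycle of a fiber with $b^2=4ac$ and
$a\ne0$, so it can be moved into a small ball of $X'_\reg$. Thus $\pi_1(X'_\reg)\cong\pi_1(B)$.
Every quasi-\'etale cover of $X'$ is therefore of the form $X''=X'\times_BB''$ with $B''\to B$
\'etale.

\emph{No cover is a product.} The singular locus of $X''$ is a copy of $B''$. Its ideal $\mathscr I$
is generated by $x_1,\dots,x_m,w$, and the equation $w^2-g$ has order two in these variables. So
\[
\mathscr I/\mathscr I^2\cong\sO_{B''}(H)^{\oplus m}\oplus\sO_{B''}(mH)
\]
is an ample vector bundle. Suppose that $X''=V_1\times V_2$ with both factors of positive dimension.
As the singular locus is irreducible, one factor, say $V_1$, is smooth. Then
$\mathscr I/\mathscr I^2$ is trivial on $V_1\times\{p\}$ for a singular point $p\in V_2$, which
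contradicts ampleness.

\emph{No cover is irreducible.} The direct image of $\sO_{X''}$ on $P_{B''}$ is
$\sO\oplus\omega_{P_{B''}}$. Therefore
\[
\sum_q h^q(X'',\sO_{X''})\,s^q=(1+s^N)(1+s^m).
\]
This is never the polynomial of an irreducible Calabi--Yau variety. It is that of an irreducible
symplectic variety only if $\{N,m\}=\{2,4\}$. Moreover $X''$ is singular, so it is not a torus. We
conclude that $X'$ and $X$ are not decomposable if $\{N,m\}\ne\{2,4\}$.

\emph{Smoothing.} If $m\le N+1$, then $-2K_P$ is base point free. For a general section $g_1$ of it,
the double covers $v^2=\phi g+tg_1$ form a projective smoothing of $X$.
\end{exmp}

\subsection{A limit of products that is not log canonical}

\begin{exmp}\label{ex:cone}
We use the classical degeneration of a variety to the cone over a hyperplane section. Let $V$ be a
product of two projective K3 surfaces, $L$ a very ample line bundle on $V$, and $D=\{s=0\}\in|L|$ a
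smooth divisor. Put $R=\bigoplus_{k\ge0}H^0(V,L^k)$, and consider the flat family
\[
\{s=ty\}\subset\Proj R[y]\times\Delta,\qquad\deg y=1.
\]
Its fibers over $\Delta^*$ are isomorphic to $V$. Since $H^1(V,L^k)=0$ for all $k$, the ring $R/s$
is the section ring of $(D,L|_D)$. So the central fiber $X$ is the normal projective cone over $D$,
and its vertex is its only singular point.

The manifold $X_\reg$ is the total space of $L|_D=K_D$. Hence $K_X\sim0$, and $X_\reg$ is simply
connected by the Lefschetz theorem. Having an isolated singularity, $X$ is neither a torus nor a
non-trivial product. By semicontinuity $h^2(X,\sO_X)\ge2$, so $X$ is neither irreducible Calabi--Yau
nor irreducible symplectic. Thus $X$ is not decomposable.
\end{exmp}

\begin{proof}[Proof of Theorem C]
For (1), take the variety $X$ of Example~\ref{ex:double} with $m=\lceil n/2\rceil$ and $N=n-m$. Then
$2\le m\le N+1$ and $\{N,m\}\neq\{2,4\}$, and $m\ge3$ when $n\ge5$. For (2), take the variety $X'$
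of the same example with $N=1$ and $m=n-1$. For (3), take Example~\ref{ex:cone}.
\end{proof}

\end{document}
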